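\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\me}[3]{\langle #1|#2|#3\rangle}

\begin{document}

\title{RG approach to the approximate entanglement bootstrap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The entanglement bootstrap derives the structure of two-dimensional gapped phases from two local entropy identities. States obeying them exactly are known to be gapped ground states, but realistic states obey them only approximately. We prove that a small constant error at a single length scale can be corrected. If a state satisfies the axioms up to such an error, then it is locally close to a pure state which is the gapped ground state of a frustration-free Hamiltonian with superpolynomially decaying interactions. In this state the recovery maps associated with the axioms, when allowed a margin, have errors that are stretched-exponentially small in the margin. The error threshold does not depend on the dimension of the sites. We assume no Hamiltonian, no translation invariance, and no nearby exact solution. The proof iterates a renormalization group (RG) map modelled on the tensor RG of Kennedy and Rychkov. Blocking alone increases the error, while blocking combined with disentanglers sends $\eps$ to $\eps^4$.
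\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns two-dimensional quantum states whose entanglement looks, at one length scale and up to a small error, like that of a gapped ground state. We will use an RG map to show that such a state is indeed close to a gapped ground state.

Put a finite-dimensional Hilbert space on each site of $\Z^2$. A site may stand for a large block of microscopic spins. The eight neighbours of a site $x$ form a ring. An \emph{arc} is a set of consecutive sites of a ring, possibly empty or the whole ring. For a state $\rho$ and complementary arcs $B,D$ around $x$, let
\begin{equation}
\Delta_x(B)=S(x|B)+S(x|D),\qquad S(x|B)=S(\rho_{xB})-S(\rho_B),
\end{equation}
where $S$ is the von Neumann entropy, with natural logarithms. Strong subadditivity gives $\Delta_x(B)\ge0$. The entanglement bootstrap \cite{SKK} postulates equality. This is called axiom A0 when one arc is empty, and axiom A1 otherwise. The exact axioms produce anyons and their fusion rules \cite{SKK}, and they imply that $\rho$ is a ground state of a gapped commuting Hamiltonian \cite{KLRS}.

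Exactness is a serious restriction. Arbitrarily weak noise destroys it, and in finite dimension it is incompatible with chirality \cite{LLMS}. The assumption one would like to make is
\begin{equation}\label{hyp}
\Delta_x(B)\le\Delta_0\qquad\text{for all $x$ and $B$},
\end{equation}
with a small constant $\Delta_0$. However, the usual arguments lose $\Delta_0$ for every site of a region, so they say nothing at long distances. The problem is whether \eqref{hyp} nevertheless determines a gapped ground state near $\rho$, in which the errors decay with the scale. Our main result, Theorem \ref{main}, shows that it does.

The strategy comes from the work of Kennedy and Rychkov \cite{KR} on classical tensor networks. They observed that plain blocking does not contract near the high-temperature fixed point. They cancelled the offending leading term by a \emph{disentangler}, a local change of basis close to the identity. Since they truncate nothing and their bounds ignore the dimension, the resulting superlinear gain can be iterated, and it beats the constants lost in blocking. To use this idea here we must overcome two difficulties:
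\begin{enumerate}
\item There is no fixed point to expand around, since $\rho$ is not assumed to be close to an exact solution. Our disentanglers will be built from the approximate data alone.
\item Condition \eqref{hyp} concerns one state, and errors measured in a state do not multiply. We must first convert it into bounds in operator norm.
\end{enumerate}

Section \ref{sec:rg} constructs the RG map and ends with the main result. Section \ref{sec:concl} lists what remains open. Appendix \ref{app:planar} proves two planar lemmas, and Appendix \ref{app:gap} derives the spectral gap from the RG flow. Earlier work, and the ideas we borrow from it, are reviewed in Appendix \ref{app:prior}.

\section{Convergence of the RG iteration}\label{sec:rg}

The construction has three steps. Type 0 is performed once, and extracts local operators from $\rho$. Type I is blocking. Type II uses type I as an ingredient, and reduces the error while increasing the scale.

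Distances in $\mathbb R^2\supset\Z^2$ are measured in the sup norm, and $S^r$ is the set of points at distance at most $r$ from $S$. Rectangles are closed and parallel to the axes. We write $\cA(S)$ for the local operators supported on the sites in $S$, so that $\cA(\emptyset)=\mathbb C$. A \emph{vector} is an element of $\cH_\Lambda\otimes\cH_{\rm aux}$, where the finite set $\Lambda$ contains the supports of all operators at hand and $\cH_{\rm aux}$ is arbitrary. By purification, states are treated as unit vectors. No constant in this paper depends on any Hilbert space dimension.

\paragraph{Moves.}
Let $Q$ be a rectangle, $\delta$ a nonempty connected subset of $\partial Q$, and $\gamma=\partial Q\setminus\delta$. A \emph{move} for $(Q,\delta)$ with margin $\mu$ is a unital completely positive map
\[
R:\cA(Q^\mu\setminus\delta^\mu)\to\cA(\gamma^\mu).
\]
We extend it by the identity outside $Q^\mu$. It then obeys the support rule
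\begin{equation}\label{supp}
O\in\cA(S),\quad S\cap\delta^\mu=\emptyset\quad\Longrightarrow\quad R(O)\in\cA\big((S\setminus Q^\mu)\cup\gamma^\mu\big).
\end{equation}
Its \emph{error} on a unit vector $\xi$ is the supremum of $|\me{\xi}{O-R(O)}{\xi}|$ over such $O$ with $\|O\|\le1$. Thus the dual channel reads only the vicinity of $\gamma$, and rebuilds the state everywhere except near $\delta$. This is the recovery form of A1. For $\delta=\partial Q$, a small error says that the inside and the outside of the collar $\delta^\mu$ are almost uncorrelated in trace norm, which is the content of A0. Since $(\partial Q)^\mu=\gamma^\mu\cup\delta^\mu$, a move restricts to a move with any larger margin.

\paragraph{Tests and gates.}
Suppose that each point $x$ of a lattice $\ell\Z^2$ carries an orthogonal projector $\Pi_x$, called a \emph{test}, and a contraction $F_x$ with $F_x\Pi_x=\Pi_x$, called a \emph{gate}. Then also $F_x^\dagger\Pi_x=\Pi_x$. The \emph{defect} of a vector on a set $Y$ is
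\[
d_Y(\xi)=\max_{x\in Y\cap\ell\Z^2}\|(1-\Pi_x)\xi\|.
\]
We order $\ell\Z^2$ by comparing the residues of $x/\ell$ modulo 3, breaking ties by the residues modulo 9, and so on. For bounded $X$, let $F_X$ be the ordered product of the gates centred in $X$. If $F_x\in\cA(x^r)$, then $F_X$ is a circuit, with layers of disjoint gates, whose depth depends only on $r/\ell$. For $r=\ell$ the depth is 9.

We will often use three elementary facts. First, if $G$ is a product of $k$ gates centred in $Y$, telescoping gives
\begin{equation}\label{fix}
\|G\xi-\xi\|,\ \|G^\dagger\xi-\xi\|\le2k\,d_Y(\xi).
\end{equation}
Second, if tests and gates have radius $r$ and $G$ is a circuit of gates of depth $t$, then
\begin{equation}\label{cone}
d_Y(G\xi)\le C(t,r/\ell)\,d_{Y^{2rt}}(\xi).
\end{equation}
Indeed, given a test, write $G=G'G''$ with $G''$ its backward light cone. The contraction $G'$ commutes with the test, and \eqref{fix} applies to $G''$. Third, if $a=g+e$ then
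\begin{equation}\label{power}
a^J=\sum_{j=0}^{J-1}a^{J-1-j}\,g\,e^j+e^J.
\end{equation}

\paragraph{Structures.}
The RG map acts on the following objects. An \emph{$(\ell,\eps)$-structure} consists of tests and gates $\Pi_x,F_x\in\cA(x^\ell)$, $x\in\ell\Z^2$, satisfying three assumptions.
\begin{itemize}
\item \textbf{S1:} $\|(1-\Pi_x)F_X\|\le\eps^{10}$ whenever $X$ contains the nine lattice points of $x^\ell$.
\item \textbf{S2:} For each square $Q$ of side $260\ell$ and each $\delta$, there is a move with margin $\ell$ whose error is at most $\eps$ on every unit vector with $d_{Q^{2\ell}}\le\eps^5$.
\item \textbf{S3:} For each square $Y$ of side $10^6\ell$, there is a unit vector with $d_Y\le\eps^5$.
\end{itemize}

The next lemma assembles large tests and gates from small ones. It will be used in both type 0 and type II.

\begin{lemma}\label{assemble}
Let $\pi_y\in\cA(y^{\ell/4})$ be tests on a finer lattice, with defect $d'$. For $x\in\ell\Z^2$, let $X_x=x^{3\ell/4}$ contain at most $\nu$ of their centres, and let $\Phi_x\in\cA(x^\ell)$ be a contraction. Suppose that for all $x$ and $\xi$:
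\begin{itemize}
\item[(a)] $\|\Phi_x\xi-\xi\|,\ \|\Phi_x^\dagger\xi-\xi\|\le\kappa\,d'_{X_x}(\xi)$;
\item[(b)] $d'_{X_x}(\Phi\xi)\le t^2\|\xi\|$ for any product $\Phi$ of at most $1400$ distinct $\Phi_z$ which includes the nine with $z\in x^\ell$.
\end{itemize}
Then there are tests and gates $\Pi_x,F_x\in\cA(x^\ell)$ such that
\begin{equation}\label{updown}
d'_{X_x}(\Pi_x\xi)\le t\|\xi\|,\qquad\|(1-\Pi_x)\xi\|\le\sqrt\nu\,t^{-1}d'_{X_x}(\xi),
\end{equation}
and the norm in S1 is at most $(\sqrt\nu+2800\kappa)\,t$.
\end{lemma}

\begin{proof}
Let $\Pi_x$ be the spectral projector of $\sum_{y\in X_x}(1-\pi_y)$ for $[0,t^2]$. This gives \eqref{updown}. Put $F_x=\Pi_x+(1-\Pi_x)\Phi_x(1-\Pi_x)$. By (a), $\|F_x-\Phi_x\|\le2\kappa t$. In S1 we may keep only the backward light cone of $\Pi_x$. It has at most $37^2<1400$ gates and includes the nine nearest. Replace each $F_z$ in it by $\Phi_z$, and use (b) and \eqref{updown}.
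\end{proof}

\subsection{Type 0}

\begin{proposition}\label{type0}
For each sufficiently large integer $\ell$ there is $\Delta_0>0$ with the following property. If $\rho$ satisfies \eqref{hyp}, there is an $(\ell,\eps)$-structure in which $\rho$ has defect at most $\eps^5$ everywhere. Here $\eps=2^{-J/30}$ and $J=\lfloor\ell^{1/4}\rfloor$.
\end{proposition}

\begin{proof}
In this proof, $o(1)$ denotes a quantity tending to zero as $\Delta_0\to0$ at fixed $\ell$, uniformly in everything else.

\emph{Single sites.}
Fix $x,B,D$, and let $\psi$ purify the restriction of $\rho$ to $x^1$ with a reference system $A$. Then $\Delta_x(B)$ equals the conditional mutual information $I(x:A|B)$. The Fawzi--Renner theorem \cite{FR} provides a channel $B\to Bx$ mapping $\psi_{AB}$ to a state $\sigma$ with $\|\sqrt\sigma\sqrt{\psi_{ABx}}\|_1\ge e^{-I(x:A|B)/2}$.

Let $V:\cH_{BxD}\to\cH_{Bx}\otimes\mathcal E$ be the isometry which moves the old $x$ and $D$ into an environment $\mathcal E$ and applies a dilation of this channel. By Uhlmann's theorem there is an isometry $W:\cH_D\to\mathcal E$ with $\|V\psi-W\psi\|^2\le\Delta_0$. Let $\pi_x\in\cA(x^1)$ be the spectral projector of $\sum_B(V-W)^\dagger(V-W)$ for $[0,\sqrt{\Delta_0}]$. Then
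\begin{equation}
\rho(1-\pi_x)=o(1),\qquad\|(V-W)\pi_x\|=o(1)\quad\text{for every arc }B.
\end{equation}
We use the $\pi_x$ both as tests and as gates, and denote their defect by $d'$.

For $O\in\cA(S)$ with $S\cap D=\emptyset$, put $R_{x,B}(O)=V^\dagger OV\in\cA((S\setminus x)\cup B)$. Since $W^\dagger OW=O$, every unit vector satisfies
\begin{equation}\label{site}
|\me{\xi}{O-R_{x,B}(O)}{\xi}|\le\big(4\|(1-\pi_x)\xi\|+o(1)\big)\|O\|.
\end{equation}
The contraction $K_{x,B}=W^\dagger V\in\cA(x^1)$ satisfies $\|(1-K_{x,B})\pi_x\|=o(1)$. If in addition $O\ge0$, then
\begin{equation}\label{dom}
K_{x,B}^\dagger OK_{x,B}=V^\dagger(O\otimes WW^\dagger)V\le R_{x,B}(O).
\end{equation}

\emph{Sweeping a square.}
Let $X$ be one of the squares $X_x$ of Lemma \ref{assemble}, with $n\times n$ sites. Order its sites by increasing $y_1+3y_2$, and let $B_y$ be the set of earlier neighbours of $y$ in $X$. In compass notation this is $\{W,SW,S,SE\}$, $\{W,SW,S\}$, $\{S,SE\}$, $\{W\}$ or $\emptyset$, so it is an arc. Let $K$ be the product of the $K_{y,B_y}$, with the earliest applied first.

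For $0\le O\le1$ in $\cA(X)$, repeated use of \eqref{dom} bounds $K^\dagger OK$ by the result of applying all the $R_{y,B_y}$ to $O$, from last to first. This result is a scalar. By \eqref{site} applied to $\rho$, it equals $\rho(O)+o(1)$. Hence
\begin{equation}\label{Krange}
\|(1-\pi_y)K\|=o(1)\qquad\text{if }y^1\subset X.
\end{equation}

The product $K$ has at most $4n$ layers of disjoint factors, one for each value of $y_1+3y_2$. A layer is $1+o(1)$ on the joint range of its commuting $\pi_y$. It therefore moves a vector of norm at most 1 by at most $2(\sum_y\|(1-\pi_y)\xi\|^2)^{1/2}+o(1)$, where $y$ runs over the layer. By Cauchy--Schwarz,
\begin{equation}\label{Kmove}
\|\xi-K\xi\|\le4\sqrt{nE(\xi)}+o(1),\qquad E(\xi)=\sum_{y\in X}\|(1-\pi_y)\xi\|^2.
\end{equation}

\emph{Shortening the light cone.}
The operator $K$ cleans $X$, but it may carry a defect across the whole square. We now replace it by an operator which cannot. Let $L$ be the ordered product of the $\pi_y$, $y\in X$, and let $T=L^\dagger L$. The detectability lemma \cite{AAV} states that if each projector commutes with all but $g$ of the others, then $E(L\xi)\le g^2(\|\xi\|^2-\|L\xi\|^2)$. Here $g=24$.

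Put $k=\lceil100\sqrt n\rceil$, and define a polynomial $p$ of degree $k$ and an operator $G$ by
\[
p(\cos^2\theta)=\frac{\sin(2k+1)\theta}{(2k+1)\sin\theta},\qquad G=L\,p(T).
\]
We have $p(1)=1$. On $[0,1]$ we have $|p|\le1$ and $(1-\lambda)p(\lambda)^2\le(2k+1)^{-2}$. So $G$ is a contraction and $E(G\xi)\le24^2(2k+1)^{-2}\|\xi\|^2$. By \eqref{Kmove}, $\|G-KG\|\le1/2$ for small $\Delta_0$.

Set $\Phi_x=G^J$. Markov's inequality for polynomials gives $|p'|\le2k^2$ on $[0,1]$, so $\|(1-p(T))\xi\|\le2k^2\|(1-T)\xi\|$. With \eqref{fix}, this proves (a) of Lemma \ref{assemble} with $\kappa$ polynomial in $\ell$.

Each $G^i$ with $i\le J$ is a linear combination of circuits of depth at most $9(2k+1)J$. By \eqref{cone},
\begin{equation}\label{gentle0}
d'_Y(G^i\xi)\le C_\ell\,d'_{Y^r}(\xi),\qquad r=18(2k+1)J=O(\ell^{3/4}).
\end{equation}
Apply \eqref{power} with $a=G$ and $g=KG$, and use \eqref{Krange} and \eqref{gentle0}. This writes $\Phi_x$ as a remainder of norm at most $2^{-J}$, plus an operator which maps unit vectors to vectors with $d'_Y=o(1)$ whenever $Y^{r+1}\subset X_x$.

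Now consider a product $\Phi$ as in (b), and a site $y\in X_x$. One of the nine centres $z$ satisfies $y^{\ell/4}\subset X_z$. Split the factor $\Phi_z$ as just described. The remainder contributes at most $2^{-J}$, because all factors are contractions. For the other part, use \eqref{gentle0} for each later factor, taking $\ell$ so large that $1401r+1\le\ell/4$. We find $\|(1-\pi_y)\Phi\|\le2^{-J}+o(1)$. So (b) holds with $t^2=2^{1-J}$.

\emph{The structure.}
Lemma \ref{assemble} gives S1, since ${\rm poly}(\ell)\,2^{-J/2}\le\eps^{10}$ for large $\ell$. By \eqref{updown}, $\rho$ has defect $o(1)$, which also gives S3.

For S2, let $C$ be the set of sites in $Q$. Split the ring of sites around $C$ into arcs $B$ and $D$, according to whether the Euclidean nearest point of $\partial Q$ lies in $\gamma$ or in $\delta$. Order $C$ as in Lemma \ref{order}, and apply the corresponding single-site maps from last to first. An operator supported in $S$, with $S\cap D=\emptyset$, ends up in $(S\setminus C)\cup B$. So this is a move with margin $\ell$. By \eqref{site} and \eqref{updown}, its error on a unit vector with $d_{Q^{2\ell}}\le\eps^5$ is at most $4|C|(t+\eps^5)+o(1)\le\eps$.
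\end{proof}

\subsection{Type I}

\begin{proposition}[Type I step]\label{typeI}
Consider an $(\ell,\eps)$-structure.
\begin{enumerate}
\item Every pair $(Q,\delta)$ has a move with margin $300\ell$ whose error is at most $C(1+{\rm diam}\,Q/\ell)^2\eps$ on unit vectors with $d_{Q^{300\ell}}\le\eps^5$.
\item For any fixed $\lambda$ and sufficiently small $\eps$, every square $Y$ of side $\lambda\ell$ has a unit vector with $d_Y\le\eps^5$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Compose the moves of S2 as prescribed by Lemma \ref{bricks} with $\mu=\ell$. There is one move for each brick $c$ which meets $Q$ but not $\delta$, and it acts within $c^{31\ell}\subset Q^{231\ell}$. The errors add, since moves do not increase norms.

It remains to check that an operator on $S=Q^{300\ell}\setminus\delta^{300\ell}$ ends up in $\gamma^{300\ell}$. A point $y$ of the final support is within $18\ell$ of a brick $c'$ which misses $Q$. If $y\in S$, then $y\in(\partial Q)^{300\ell}$, and so $y\in\gamma^{300\ell}$. Otherwise $y\in c^{31\ell}$ for one of the bricks $c$. Disjoint bricks are at least $100\ell$ apart, so $c$ touches $c'$. Thus $c$ meets $\partial Q$, necessarily in $\gamma$, and $y\in\gamma^{231\ell}$.

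2. Put $m=300\ell$. Suppose the claim holds for all rectangles of size $w\times h$, where $w,h\ge10^5\ell$. Let $\xi_1,\xi_2$ be the vectors for $[0,w]\times[0,h]$ and for its translate by $(w/2,0)$. Part 1 with $\gamma=\emptyset$ shows that their reduced states agree to $O(\eps)$ on the overlap shrunk by $3m$.

Let $R$ be the move of part 1 for $Q=[3w/4,\,3w/2-5m]\times[5m,\,h-5m]$, with $\gamma$ the left side. Then $\varphi(O)=\me{\xi_1}{R(O)}{\xi_1}$ is a state on $Y=[0,\,3w/2-7m]\times[7m,\,h-7m]$. Consider a test supported in $Y$. If it misses $Q^m$, then $R$ leaves it unchanged and $\varphi(1-\Pi_x)\le\eps^{10}$. Otherwise $R(1-\Pi_x)$ is supported in $\gamma^{m+2\ell}$, inside the shrunk overlap. We may then replace $\xi_1$ by $\xi_2$, on which $R$ has error $O(\eps)$. In both cases $\varphi(1-\Pi_x)=O(\eps)$.

Purify $\varphi$ and apply the ordered product of the gates supported in $Y$. By \eqref{fix} the norm stays above $1/2$. By S1 the normalized vector has defect at most $2\eps^{10}$ on $Y$ shrunk by $2\ell$. This proves the claim for size $(3w/2-20m)\times(h-20m)$. Starting from S3 and alternating the two directions, we reach any fixed size.
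\end{proof}

\subsubsection{Why blocking is not enough}

Type I multiplies the error by the area, and this loss is real. Let $\rho$ be a product of identical mixed states of small entropy $s$. Then $\Delta_x(B)=2s$, while the same quantity for a block of $N$ sites is $2Ns$. So $\rho$ itself need not improve at long distances. The RG map must change the set of admissible states, which it does by changing the tests.

\subsection{Type II}

This step has four parts.
\begin{itemize}
\item[II.1] Conjugate each test and gate by a disentangler which cancels the leading errors in S1.
\item[II.2] Correct the moves order by order. This spoils their positivity.
\item[II.3] Restore complete positivity.
\item[II.4] Assemble tests and gates at the new scale.
\end{itemize}

\begin{proposition}[Type II step]\label{typeII}
There are absolute constants $b\in\mathbb N$ and $\eps_*>0$ such that any $(\ell,\eps)$-structure with $\eps\le\eps_*$ gives rise to an $(\ell',\eps^4)$-structure with $\ell'=b\ell$. Its tests $\Pi'_x$ satisfy
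\begin{align}
\|(1-\Pi_y)\Pi'_x\|&\le\eps^9\qquad\text{if }|y-x|\le3\ell'/4,\label{down}\\
\|(1-\Pi'_x)\xi\|&=O\big(d_{x^{\ell'}}(\xi)+\eps^{10}\|\xi\|\big).\label{up}
\end{align}
\end{proposition}

\begin{proof}
We will use three lengths: $r$, $m=30r$ and $\ell'=10^4m$. The integer $r/\ell\ge1000$ is fixed in II.1 by counting circuit layers, independently of any error estimate. All sets on which we apply gates or moves have diameter at most $10^7\ell'$. The constants in $O(\cdot)$ are therefore absolute, and $\eps_*$ is chosen last.

\emph{Step II.1.}
Fix $x$ and a set $X\supset x^{4000\ell}$, and consider the circuit $F_X^{10}$. Number its ten copies of $F_X$ so that copy 1 is applied last. Let $r_j=\ell+400(j-1)\ell$. Take the gates of copy $j$ centred in $x^{r_j}$, together with their forward light cone, and let $G_j$ be their ordered product. Its gates are centred within $r_j+180\ell$ of $x$, so it does not depend on $X$. These sets of gates are nested and closed towards the future. Hence
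\[
G_{j+1}=G_jH_{j+1},\qquad F_X^{10}=G_{10}\times(\text{a contraction}).
\]

By S1, $\|(1-\Pi_x)G_1\|\le\eps^{10}$. The circuit $H_{j+1}$ first applies some $F_{X'}$ with $X'\supset x^{r_{j+1}}$, and then at most 90 further layers. By S1 and \eqref{cone}, it maps unit vectors to vectors with defect $O(\eps^{10})$ on $x^{r_j+180\ell}$. So \eqref{fix} gives $\|(1-G_j)H_{j+1}\|=O(\eps^{10})$.

Define $M_0=1-\Pi_x$ and $M_j=M_{j-1}(1-G_j)$. The errors now multiply, because
\begin{equation}
M_jG_{j+1}=M_{j-1}(1-G_j)G_jH_{j+1}=(M_{j-1}G_j)\,(1-G_j)H_{j+1}.
\end{equation}
Thus $\|M_{j-1}G_j\|=O(\eps^{10j})$, and $M=M_9$ satisfies
\[
M=(1-\Pi_x)M,\qquad\|M-(1-\Pi_x)\|=O(\eps^{10}),\qquad\|MF_X^{10}\|=O(\eps^{100}).
\]
Let $\pi_x$ be the projector onto $\ker M$. Explicitly,
\begin{equation}\label{kernel}
1-\pi_x=M^\dagger(MM^\dagger+\Pi_x)^{-1}M.
\end{equation}
It follows that
\begin{equation}\label{newtest}
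\|\pi_x-\Pi_x\|=O(\eps^{10}),\qquad\|(1-\pi_x)F_X^{10}\|=O(\eps^{100}).
\end{equation}
Close projectors are conjugate by a unitary close to 1. So there is a unitary $u_x=1+O(\eps^{10})$ in $\cA(x^{4000\ell})$ with $\pi_x=u_x\Pi_xu_x^\dagger$. This is the disentangler. The operators $f_x=u_xF_xu_x^\dagger$ are gates for the tests $\pi_x$. We denote the defect of these tests by $d'$.

For a general set $X$, put $\Phi_X=f_X^{100}$. This is a circuit of bounded depth. For a suitable $r$ we have $\pi_x\in\cA(x^r)$, $\Phi_X\in\cA(X^r)$, and
\begin{align}
\|\Phi_X\xi-\xi\|,\ \|\Phi_X^\dagger\xi-\xi\|&=O(d'_X(\xi)),\label{P1}\\
d'_Y(\Phi_X\xi)&=O(d'_{Y^r}(\xi)),\label{P2}\\
d'_Y(\Phi_X\xi)&=O(\eps^{100})\|\xi\|\qquad\text{if }Y^r\subset X.\label{P3}
\end{align}
The first two estimates are \eqref{fix} and \eqref{cone}. For the third, use \eqref{power} with $a=f_X^{10}$, $g=F_X^{10}$ and $J=10$. Here $e=O(\eps^{10})$, so $e^{10}=O(\eps^{100})$. In every other term, $g$ produces defect $O(\eps^{100})$ by \eqref{newtest}, and the later factors preserve this bound by \eqref{cone}.

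\emph{Step II.2.}
Call a vector \emph{clean on $Y$} if its norm is $O(1)$ and $d'_Y=O(\eps^{20})$.

\begin{lemma}\label{linear}
For each $(Q,\delta)$ there is a linear map $\tilde R$ of norm at most 2 which obeys \eqref{supp} with $\mu=m$, such that
\[
\me{\chi}{O-\tilde R(O)}{\xi}=O(\eps^{10})\|O\|
\]
whenever $O$ is supported off $\delta^m$ and $\chi,\xi$ are clean on $Q^m$.
\end{lemma}

\begin{proof}
For $j=1,\dots,10$ let $Q_j=Q^{2jr}$. Let $\delta_j,\gamma_j$ be the images of $\delta,\gamma$ under the affine stretch from $Q$ to $Q_j$, which moves points by at most $2jr$. Let $R_j$ be the move of Proposition \ref{typeI} for $(Q_j,\delta_j)$.

Let $P_j$ be the spectral projector for $[0,\eps^{20}]$ of $\sum_x(1-\pi_x)$, with $x\in Q_j^{300\ell}$. Clean vectors satisfy $\|(1-P_j)\xi\|=O(\eps^{10})$. Unit vectors in the range of $P_j$ have $d=O(\eps^{10})\le\eps^5$ on $Q_j^{300\ell}$, so $R_j$ has error $O(\eps)$ on all of them.

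Starting from $O_0=O\in\cA(S)$, define
\[
O_j=P_j\big(O_{j-1}-R_j(O_{j-1})\big)P_j,\qquad\tilde R(O)=\sum_{j=1}^{10}R_j(O_{j-1}).
\]
The operator $O_j$ is supported in $S\cup Q_j^{300\ell+r}$. This set misses $\delta_{j+1}^{300\ell}$, so the recursion is well defined. Each term of $\tilde R(O)$ is supported in $(S\setminus Q)\cup\gamma^m=(S\setminus Q^m)\cup\gamma^m$.

The norm of an operator is at most twice its numerical radius, so $\|O_j\|=O(\eps)\|O_{j-1}\|$. For clean vectors,
\[
\me{\chi}{O_{j-1}}{\xi}=\me{\chi}{R_j(O_{j-1})}{\xi}+\me{\chi}{O_j}{\xi}+O(\eps^{10})\|O\|.
\]
Summing over $j$ proves the lemma.
\end{proof}

\emph{Step II.3.}
Let $Q$ be a square of side $260\ell'$, and fix $\delta$. We will construct a move with margin $\ell'$ whose error is $O(\eps^5)$ on every unit vector $\xi$ which is clean on $Q^{\ell'}$.

Regard the move $R$ of Proposition \ref{typeI} as having margin $m$. Its error on $\xi$ is $O(\eps)$. Write $R(O)=V^\dagger OV$ with an isometry $V:\cH_{\gamma^m}\to\cH_{Q^m}\otimes\mathcal E$, which puts the output sites of $\delta^m$ in a fixed pure state. When $V$ is applied, the old sites of $Q^m\setminus\gamma^m$ become part of the auxiliary space. Define
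\[
L=\Phi_XV,\qquad X=Q^{4m}\setminus\delta^{7m}.
\]
The support of $\Phi_X$ lies in $Q^m\cup\gamma^{5m}$. So, among the original sites, $L$ reads only those of $\gamma^{5m}$, and $L^\dagger L\in\cA(\gamma^{5m})$.

The vector $V\xi$ has $d'_X=O(\sqrt\eps)$, so $\|L\xi\|\ge1/2$ by \eqref{P1}. Moreover,
\begin{equation}\label{Lclean}
L\xi\ \text{ is clean on }\ Q^{\ell'/2}\setminus\delta^{9m}.
\end{equation}
Inside $Q^{3m}$ this follows from \eqref{P3}. Outside it follows from \eqref{P2}, since $V$ does not affect tests centred outside $Q^{2m}$.

Next we replace the postselected operation $L$ by an isometry. Let $\Psi=\Phi_{\gamma^{8m}}\in\cA(\gamma^{9m})$ and $O_*=\Psi L^\dagger L$. The vector $O_*\xi$ is clean on $Q^{\ell'/2}$, by \eqref{P3} on $\gamma^{7m}$ and by \eqref{P2} elsewhere. Apply Lemma \ref{linear} to the rectangle $Q^{11m}$ and its whole boundary. It maps $O_*$ to a scalar $\lambda$. Taking $\chi=(O_*-\lambda)\xi$ in the lemma gives $\|\chi\|^2=O(\eps^{10})$.

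Since $\Psi^\dagger\xi=\xi+O(\eps^{20})$, the positive operator $A=\Psi L^\dagger L\Psi^\dagger$ satisfies $A\xi=\lambda\xi+O(\eps^5)$. Pairing with $\xi$ shows that $\lambda=\|L\xi\|^2+O(\eps^5)$. As $\|L\xi\|\ge1/2$, we get $\sqrt A\,\xi=\|L\xi\|\,\xi+O(\eps^5)$.

Take the polar decomposition $L\Psi^\dagger=V'\sqrt A$, with $V'$ extended to an isometry on $\cH_{\gamma^{9m}}$. It does not depend on $\xi$, and
\begin{equation}\label{polar}
V'\xi=\xi'+O(\eps^5),\qquad\xi'=L\xi/\|L\xi\|.
\end{equation}
The map $R'(O)=V'^\dagger OV'$ is a move with margin $\ell'$.

To bound its error, let $O$ be supported off $\delta^{\ell'}$ with $\|O\|\le1$. Apply Lemma \ref{bricks} with $\mu=m$ to the rectangle $Q^{50m}$ and the connected set $\delta^{50m}$, using the linear maps of Lemma \ref{linear}. These maps need cleanliness only on sets $c^{31m}\subset Q^{281m}\setminus\delta^{9m}$, where both $\xi$ and $\xi'$ are clean by \eqref{Lclean}. We obtain an operator $O'$ of norm $O(1)$, supported outside $Q^{9m}$. On each of $\xi$ and $\xi'$, its expectation differs from that of $O$ by $O(\eps^{10})$.

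The isometry $V'$ does not touch the support of $O'$. By \eqref{polar}, $O'$ therefore has the same expectation on $\xi$ and $\xi'$ up to $O(\eps^5)$. Hence so does $O$, and $R'$ has error $O(\eps^5)$.

\emph{Step II.4.}
Apply Lemma \ref{assemble} at scale $\ell'$, with $\Phi_x=\Phi_{X_x}$ and $t=\eps^{49}$. Condition (a) is \eqref{P1}. For (b), given $y\in X_x$, choose one of the nine centres $z$ with $y^{\ell'/4}\subset X_z$. Use \eqref{P3} for that factor and \eqref{P2} for the later ones, noting that $1401r\le\ell'/4$.

We check the three assumptions with $\eps$ replaced by $\eps^4$. The norm in S1 is $O(\eps^{49})\le\eps^{40}$. A unit vector with new defect at most $\eps^{20}$ on $Q^{2\ell'}$ is clean on $Q^{\ell'}$ by \eqref{updown}. Step II.3 then gives error $O(\eps^5)\le\eps^4$, which is S2. For S3, take the vector of Proposition \ref{typeI} for the square $Y^{\ell'}$ and apply $\Phi_{Y^{\ell'}}$. Its norm stays above $1/2$ by \eqref{P1}. Its new defect on $Y$ is $O(\eps^{51})$ by \eqref{P3} and \eqref{updown}.

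Finally, \eqref{down} follows from \eqref{updown} and \eqref{newtest}. For \eqref{up}, compare $\xi$ with $\Phi_{x^{\ell'}}\xi$, using \eqref{P1}, \eqref{P3} and \eqref{updown}.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{main}
There is an absolute constant $a>0$ such that for every $\tau>0$ there is $\Delta_0>0$ with the following property. For any state $\rho$ on $\Z^2$ satisfying \eqref{hyp}, there is a pure state $\omega$ such that:
\begin{enumerate}
\item $|\omega(O)-\rho(O)|\le\tau\|O\|$ whenever the support of $O$ has diameter at most $1/\tau$.
\item For every $(Q,\delta)$ and $\mu\ge1$, there is a move with margin $\mu$ whose error on $\omega$ is at most $C(1+{\rm diam}\,Q)^2e^{-c\mu^a}$.
\item There are operators $0\le h_x\le C$, $x\in\Z^2$, with ${\rm dist}(h_x,\cA(x^r))\le C_kr^{-k}$ for all $k,r\ge1$, such that $\omega$ is the only state with $\omega(h_x)=0$ for all $x$. For every local $O$,
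\begin{equation}\label{gap}
\sum_x\omega(O^\dagger h_xO)\ge\omega(O^\dagger O)-|\omega(O)|^2.
\end{equation}
\end{enumerate}
The constants $c,C,C_k$ depend only on $\tau$ and $k$.
\end{theorem}

Inequality \eqref{gap} says that, in the GNS representation of $\omega$, the Hamiltonian $\sum_xh_x$ has a nondegenerate ground state and a gap of at least 1.

\begin{proof}
Apply Proposition \ref{type0} with $\ell_0\ge1/\tau$ so large that its error $\eps_0$ is below $\tau/2$, $\eps_*$ and $1/10$. Iterating Proposition \ref{typeII} gives structures with tests $\Pi^n_x$, gates $F^n_x$, and
\[
\ell_n=b^n\ell_0,\qquad\eps_n=\eps_0^{4^n}.
\]
For each $N$, take the vector of S3 for the square centred at the origin. Let $\omega$ be a weak-$*$ limit point of the corresponding states. Applying \eqref{down} along a chain of nearest lattice points of levels $n,n+1,\dots,N$, and letting $N\to\infty$, we get
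\begin{equation}\label{omega}
\omega(1-\Pi_x^n)^{1/2}\le\sum_{j\ge n}\eps_j^9\le2\eps_n^9.
\end{equation}

In particular, both $\omega$ and $\rho$ have defect at most $\eps_0^5$ at level 0. Assumption S2 with $\delta=\partial Q$ then gives part 1. For part 2, use Proposition \ref{typeI} at the largest level with $300\ell_n\le\mu$. This gives $a=\log4/\log b$. For $\mu<300\ell_0$ the bound is trivial when $C$ is large. Part 3 is proved in Appendix \ref{app:gap}. Its uniqueness statement implies that $\omega$ is pure.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that the entanglement bootstrap tolerates a constant error. A condition on the reduced states of $3\times3$ squares guarantees a nearby gapped ground state on the infinite plane, together with accurate recovery maps at all large scales. The hypothesis does not refer to a solvable model. It therefore covers any chiral spin state which obeys \eqref{hyp} after blocking, although we have not verified \eqref{hyp} for a particular chiral model.

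The result has several limitations. Part 2 of the theorem concerns recovery with a margin. We have not proved that the entropy combination in A1, which allows no margin, tends to zero in $\omega$. The Hamiltonian has rapidly decaying tails, and we have not shown that they can be cut off. We worked only on the plane. Finally, we made no attempt to optimize constants, and $\Delta_0$ is far too small for numerical use.

It would be interesting to extend the method to higher dimensions. Step II.1 does not use planarity, so the main task is to find a family of moves which is closed under blocking.

\appendix

\section{Two planar lemmas}\label{app:planar}

\begin{lemma}\label{order}
Let $C$ be a rectangle of sites, and let $B,D$ be complementary arcs of the ring around it. The sites of $C$ can be ordered so that, for each site, its neighbours which are earlier or lie in $B$ form an arc.
\end{lemma}

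\begin{proof}
We use induction on $|C|$. Split $C$ into rectangles $C_1,C_2$. Let $\Gamma_i$ be the path in which the rings of $C$ and $C_i$ intersect. The interiors of these two paths are disjoint. The induction hypothesis lets us place $C_1$ before $C_2$ if $B\cap\Gamma_1$ and $D\cap\Gamma_2$ are subpaths, possibly empty.

If $B\cap\Gamma_1$ is not a subpath, then $D$ lies in the interior of $\Gamma_1$. So $D\cap\Gamma_1$ is a subpath. So is $B\cap\Gamma_2$, since it contains the interior of $\Gamma_2$. We can then place $C_2$ first. The case where $D\cap\Gamma_2$ is not a subpath is symmetric.
\end{proof}

Given $\mu>0$, tile the plane by closed squares of side $200\mu$, called \emph{bricks}, with each row shifted by half a brick. Every brick has six neighbours, and disjoint bricks are at least $100\mu$ apart.

\begin{lemma}\label{bricks}
Let $\delta$ be a nonempty connected subset of a rectangle $Q$. The bricks meeting $Q$ but not $\delta$ can be ordered as $c_1,\dots,c_M$, and given nonempty connected sets $\delta_i\subset\partial(c_i^{30\mu})$, so that the following holds. Let $R_i$ be any maps obeying \eqref{supp} for $(c_i^{30\mu},\delta_i)$ with margin $\mu$. If $O$ is supported off $\delta^{200\mu}$, then $R_M\cdots R_1(O)$ is well defined, and it is supported within $18\mu$ of the bricks which miss $Q$.
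\end{lemma}

\begin{proof}
Call the bricks meeting $\delta$ the \emph{hole}, and all other bricks of the plane \emph{remaining}. The hole is connected. We enlarge it one brick at a time, until it contains all bricks meeting $Q$. A remaining brick which meets $Q$ is \emph{removable} if its neighbours in the hole form a nonempty set of consecutive bricks around it.

We claim that a removable brick exists until the process ends. Suppose not, and consider any remaining brick $c$ which meets $Q$ and touches the hole. There is at least one. As $c$ is not removable, a closed curve through $c$ and the hole separates two remaining neighbours of $c$. So deleting $c$ from the graph of remaining bricks leaves at least two components adjacent to $c$. The bricks missing $Q$ form an infinite connected set. Hence one of these components, $P$, is finite and consists of bricks meeting $Q$.

Choose $c$ and $P$ with $|P|$ minimal. A topmost brick $c'$ of $P$ has two neighbours above it. At most one of them is $c$, so another lies in the hole. Thus deleting $c'$ also leaves two components adjacent to $c'$. One of them does not contain $c$, and so lies in $P\setminus\{c'\}$. This contradicts minimality.

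We now follow the support. We maintain that it lies in $\bigcup_vv^{t_v}$, where $v$ runs over the remaining bricks and $t_v\le18\mu$ is $3\mu$ times the number of neighbours of $v$ removed so far. This holds initially with all $t_v=0$. When $c=c_i$ is removed, put
\[
\gamma_i=\partial(c^{30\mu})\cap\bigcup_{v\ne c}v^{t_v+2\mu},\qquad\delta_i=\partial(c^{30\mu})\setminus\gamma_i.
\]
The curve $\partial(c^{30\mu})$ crosses the six neighbours of $c$ in cyclic order, spending length at least $160\mu$ in each. Thickening a neighbour extends its portion by at most $20\mu$ at each end. Since $c$ is removable, $\delta_i$ is nonempty and connected. By construction, $\delta_i^\mu$ misses the current support. Rule \eqref{supp} deletes $c^{t_c}$ and increases $t_v$ by at most $3\mu$ for the neighbours $v$ of $c$, as required.
\end{proof}

\section{The spectral gap}\label{app:gap}

Here we prove part 3 of Theorem \ref{main}. Let $\Omega$ be the GNS vector of $\omega$. Constants may now depend on $\ell_0$. A sequence is \emph{rapid} if it is $O(\ell_j^{-k})$ for every $k$. For example, ${\rm poly}(\ell_j)\,\eps_{j-1}$ is rapid.

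\subsection{Gates which fix the ground state}

For $x\in\ell_n\Z^2$ put $x_n=x$, and let $x_{j+1}$ be a point of $\ell_{j+1}\Z^2$ nearest to $x_j$. Define
\[
M_j=(1-\Pi^n_{x_n})\cdots(1-\Pi^j_{x_j})\in\cA(x^{2\ell_j}).
\]
By \eqref{down}, $\|M_{j+1}-M_j\|\le\eps_j^9$, so $M_j$ converges in norm to some $M$. By \eqref{omega}, $M\Omega=0$. As in \eqref{kernel}, define projectors and a contraction by
\[
q^n_x=M^\dagger(MM^\dagger+\Pi^n_x)^{-1}M,\qquad p^n_x=1-q^n_x,\qquad g^n_x=p^n_x+q^n_xF^n_xq^n_x.
\]
Then $q^n_x\Omega=0$, and both $g^n_x$ and its adjoint fix $\Omega$. The operators $p^n_x,g^n_x$ are within $O(\eps_n^9)$ of $\Pi^n_x,F^n_x$. For every $j\ge n$ they are within $O(\eps_j^9)$ of $\cA(x^{2\ell_j})$. Approximating $M$ by $M_{j-1}$ and applying \eqref{down} to its last factor, we also get
\begin{equation}\label{nested}
\|q^n_x\,p^j_z\|=O(\eps_{j-1}^9)\qquad\text{if }j>n,\ |x-z|\le2\ell_j/3.
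\end{equation}

\subsection{Light cones}

Order all the $g^i_y$ first by increasing level, and then as in Section \ref{sec:rg}. Let $G$ be a finite ordered product of gates of level at most $n$. Fix $x\in\ell_n\Z^2$ and $R\ge100\ell_n$. Let $\cC$ be the smallest set of factors which contains every factor centred at distance less than $R$ from $x$ or from a later member of $\cC$.

At level $i$, group the gates by residue modulo the least power $3^s$ with $3^s\ell_i\ge R$. Each group is consecutive in the order, and its members are at least $R$ apart. There are at most $R^2$ groups in all. So $\cC$ lies in $x^{2R^3}$ and has $O(R^6)$ members.

Let $j\ge n$ be the largest level with $4\ell_j<R$. The commutators of one gate with all gates at distance at least $R$ have total norm $O(\sum_{i\ge j}\ell_{i+1}^2\eps_i^9)=O(R^2\eps_j^9)$. Move the factors of $\cC$ to the right of the others, and commute $q^n_x$ through the others. Writing $G_\cC$ for the ordered product over $\cC$, we obtain
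\begin{equation}\label{tailcone}
\|q^n_xG\xi\|\le\|q^n_xG_\cC\xi\|+O(R^8\eps_j^9)\|\xi\|.
\end{equation}
If $O\in\cA(x^{R/2})$, the same argument with the forward cone $\cC'$ gives
\begin{equation}\label{forward}
GO\Omega=G_{\cC'}O\Omega+O(R^8\eps_j^9)\|O\|,
\end{equation}
because the other factors fix $\Omega$.

\subsection{The Hamiltonian}

Subtracting a constant from $O$ changes neither side of \eqref{gap}. So let $\xi=O\Omega$ be orthogonal to $\Omega$. Take $N$ large and $R_N=100\ell_N$. Let $\Lambda_N=0^{10R_N^3}$ and $\Lambda_{n-1}=\Lambda_n^{200\ell_n}$. Let $G$ be the ordered product of all $g^n_x$ with $n\le N$ and $x\in\Lambda_n$.

\emph{The product kills $\xi$.}
Put $\chi=G\xi$, which is orthogonal to $\Omega$. In \eqref{tailcone} with $R=R_N$, replace the gates of level $N$ by the $F^N_y$ and use S1. This shows that $\chi$ has level-$N$ defect $O(R_N^8\eps_N^9)$ on $0^{9R_N^3}$. By \eqref{forward}, $\chi=O'\Omega+o(1)$ as $N\to\infty$, where $O'\in\cA(0^{3R_N^3})$ has bounded norm.

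Suppose $\|\chi\|$ stays above a positive constant along a subsequence. Then all unit vectors in the span of $\chi$ and $\Omega$ eventually have defect at most $\eps_N^5$. Apply Proposition \ref{typeI} with $Q=0^{5R_N^3}$ and $\delta=\partial Q$. It shows that the compression of $O'$ to this span is a scalar up to $o(1)$. Hence $\|\chi\|^2=\me{\chi}{O'}{\Omega}+o(1)=o(1)$, a contradiction. So $\|G\xi\|\to0$.

\emph{The loss of norm is almost local.}
Since $\|g^n_x\eta\|\ge\|p^n_x\eta\|$ for any vector $\eta$, telescoping gives
\begin{equation}\label{loss}
\|\xi\|^2-\|G\xi\|^2\le\sum_{n,x}\|A^n_x\xi\|^2,\qquad A^n_x=q^n_xG_{<},
\end{equation}
where $G_<$ is the product of the factors preceding $g^n_x$. Fix $A=A^n_x$. For $j>n$, let $p^j,q^j$ be the level-$j$ projectors at a lattice point nearest to $x$. We claim that there is a rapid sequence $a_j$, independent of $n,x,N$ and $O$, with
\begin{equation}\label{rapid}
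\|A\|\le a_n,\qquad\|Ap^j\|\le a_j\quad(j>n).
\end{equation}

The first bound is trivial for $n=0$. For $n\ge1$, use \eqref{tailcone} with $R=100\ell_n$. Replace $q^n_x$ and the gates of levels $n-1$ and $n$ in $\cC$ by their strictly local versions. The cone contains every gate of level $n-1$ centred in $x^{99\ell_n}$. By S1 and \eqref{up}, these gates leave level-$n$ defect $O(\eps_{n-1}^{10})$ on $x^{90\ell_n}$. By \eqref{cone}, the gates of level $n$ preserve this bound at $x$. So $\|A\|\le{\rm poly}(\ell_n)\,\eps_{n-1}^9$.

For the second bound, put $R=(\ell_j/12)^{1/3}$. If $R<100\ell_n$, then $\ell_j=O(\ell_n^3)$ and the first bound suffices, after enlarging the sequence $a_j$. Otherwise \eqref{tailcone} applies, with a rapid error and with $\cC\subset x^{\ell_j/6}$. By \eqref{nested}, on the range of $p^j$ each gate of $\cC$ is $1+O(\eps_{j-1}^9)$ and $q^n_x$ is $O(\eps_{j-1}^9)$. This proves \eqref{rapid}.

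Let $P_j=p^{n+1}\cdots p^j$ and $P_n=1$. By \eqref{nested}, $\|P_j-p^j\|=O(j\eps_{j-1}^9)$ for $j>n$. So $\|AP_j\|$ is also bounded by a rapid sequence. Insert $1=\sum_{j=n+1}^JP_{j-1}q^j+P_J$ and let $J\to\infty$. With Cauchy--Schwarz we obtain
\[
\|A\xi\|^2\le\sum_{j>n}a'_j\,\|q^j\xi\|^2,
\]
where $a'_j>0$ is rapid.

In \eqref{loss}, each $q^j_z$ is used by $O(\ell_j^2)$ pairs $(n,x)$. Letting $N\to\infty$, we conclude that
\[
\|\xi\|^2\le\sum_{j\ge1}w_j\sum_{z\in\ell_j\Z^2}\|q^j_z\xi\|^2,\qquad w_j=C\ell_j^2a'_j.
\]
This is \eqref{gap} for $h_x=\sum_jw_jq^j_x$, where the sum is over $j\ge1$ with $x\in\ell_j\Z^2$. The norm and locality bounds on $h_x$ hold because $w_j$ and $\eps_j$ are rapid.

Finally, a state which vanishes on all $h_x$ has level-$j$ defect $O(\eps_j^9)$ for every $j\ge1$. By S2 with $\delta=\partial Q$, it agrees with $\omega$ to within $2\eps_j$ on $0^{\ell_j}$ for all large $j$. So it equals $\omega$.

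\section{Prior literature}\label{app:prior}

\subsection{Exact and asymptotic axioms}

The axioms were introduced by Shi, Kato and Kim \cite{SKK}, who also showed how to pass from small regions to large ones by adding one site at a time. Our sweeps follow this idea. Kim, Lin, Ranard and Shi \cite{KLRS} proved that the exact axioms give a commuting local parent Hamiltonian with a stable gap. This is the closest earlier result. Its conclusion is stronger than ours, but it requires $\Delta_0=0$. Kato and Ogata \cite{KO} relate the exact axioms to superselection theory.

Liu and van Luijk \cite{LvL} consider axioms which hold in the limit of large regions, and identify this form of A1 with Haag duality for cones. There the decay of the error is an assumption. We know of no earlier result deriving decay, or a spectral gap, from a fixed nonzero error at one scale.

\subsection{Margins}

A finite-depth circuit can produce spurious entropy terms which persist at all scales \cite{ZH}, so A1 is not a property of a phase. Recovery maps which may discard a margin are preserved by such circuits. This idea is used by Kim, Kim and Ranard \cite{KKRlearn}, and extendible states are studied by Kim, Kitaev and Ranard \cite{KKR}. Our moves are a variant of that notion.

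\subsection{Stability and error reduction}

The gap stability theorems \cite{BHM,MZ} start from an exactly frustration-free Hamiltonian, with control at all scales. The proof in \cite{BHM} is also a superlinearly convergent iteration of local unitaries. Finite-size criteria such as Knabe's \cite{Knabe} use a single scale, but they assume exact frustration-freeness as well. Kitaev \cite{Kitaev} proved a dimension-independent error reduction theorem for approximate $C^*$-algebras, and applied it to almost idempotent channels. That work is close to ours in spirit, but it concerns one system with a globally small error.

From \cite{KR} we take the design of the RG step described in the introduction. We use none of its theorems. In type 0, the contraction $W^\dagger V$ is related to the operator form of weak monotonicity of Lin, Kim and Hsieh \cite{LKH}. The use of a Chebyshev polynomial of the detectability operator, to gain a square root in the size of a light cone, comes from Gosset and Huang \cite{GH}. The combinatorial half of Lemma \ref{bricks} is a standard fact about thinning planar shapes; compare \cite{Ronse}.

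\end{document}
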